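\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[mathscr]{euscript}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\A}{\mathscr{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
We pair the holomorphic eigenforms on a cyclic cover of the plane, branched along a line arrangement, with their duals. The pairing splits into local products, one for each cyclic flat of rank two, and these satisfy a quadratic relation. Our main result comes from averaging that relation. For a complex arrangement of rank at least three, every rank one local system with nontrivial monodromy around each hyperplane has first cohomology of dimension at most $7$. It follows that the Milnor fibre of $n$ hyperplanes has first Betti number at most $n+15$. The same argument bounds the degree of the Alexander polynomial of an irreducible plane curve with nodes and cusps by $28$.
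\end{abstract}

\title[Uniform bounds for the first Milnor monodromy]{Uniform bounds for the first Milnor monodromy of hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The complement of a hyperplane arrangement has well understood cohomology, but its finite covers do not. Even their first Betti numbers are hard to control. In this article we ask how large the new part of the first cohomology can be, and we show that for the Milnor fibre it is bounded by an absolute constant.

Let $\A$ be a central complex arrangement of $n$ hyperplanes, of rank at least $3$, with defining polynomial $Q$ and Milnor fibre $F=\{Q=1\}$. The monodromy on $H^1(F,\C)$ has characteristic polynomial
\begin{equation}\label{eq:Delta}
\Delta_\A(t)=(t-1)^{n-1}\prod_{1<N\mid n}\Phi_N(t)^{e_N},
\end{equation}
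where $\Phi_N$ is the $N$th cyclotomic polynomial. The known examples have $e_N=0$ for $N\geq5$ and $e_N\leq2$ for all $N$, and it is a long-standing problem to decide whether this always holds; see \cite{PS17,Dim17}. The general upper bounds of Massey \cite{Mas96} and of Cohen, Dimca and Orlik \cite{CDO03} grow with $n$. Papadima and Suciu \cite{PS17} proved that $e_3\leq2$ when no rank two flat has multiplicity $6,9,12,\ldots$. To our knowledge, it has been open whether $b_1(F)-n$ is bounded at all.

The same problem arises for any rank one local system with nontrivial monodromy around every hyperplane. Libgober and Yuzvinsky \cite{LY00} and Falk and Yuzvinsky \cite{FY07} related resonance to pencils of curves, and Yuzvinsky \cite{Yuz09} showed that such a pencil has at most four special fibres. This controls the general point of a positive-dimensional component of the jump locus. It does not control isolated or special torsion points, and the Milnor fibre is governed by particular torsion points.

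Our construction resembles one of Denham and Steiner \cite{DS21}. They study a linear realization $W$ of a matroid together with its dual $W^\perp$, through the products $f_ig_i$ of their coordinates. These generate a bigraded \emph{ideal of pairs}, whose components are indexed by cyclic flats and whose relations in low bidegree encode logarithmic derivations. Here we take a space of eigenforms and its dual, and we form one product for each cyclic flat of rank two. These products satisfy linear relations in bidegree $(1,1)$ and a quadratic relation in bidegree $(2,2)$. The latter limits the dimension of the space.

A second motivation comes from irreducible plane curves with only nodes and cusps. Their Alexander polynomials are powers of $t^2-t+1$, and Libgober \cite{Lib07} asked whether the exponent is bounded. The bounds of Cogolludo-Agust\'in and Libgober \cite{CL14} and of Kloosterman \cite{Klo13} are linear in the degree of the curve.

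\subsection{Organization and main results}
In \S\ref{sec:prelim}, we recall what we need about line arrangements and cyclic covers. We also prove an inequality for Hermitian forms by the averaging argument of Welch \cite{Wel74} and of Delsarte, Goethals and Seidel \cite{DGS75}.

In \S\ref{ss:relations}, we define the local products and establish their relations. In \S\ref{ss:inequality}, we deduce an inequality between the dimension of an eigenspace and the multiplicities of the arrangement (Theorem~\ref{thm:ineq}). For a single eigenform, this is a Hodge index argument of the kind found in \cite{LY00}; see \cite{CDO03,Xie26} for related vanishing criteria. The new point is its dependence on the dimension. Combining it with an inequality of Langer \cite{Lan03}, we obtain our main result (Theorem~\ref{thm:main}): if $U$ is the projective complement of $\A$ and the character $\chi$ is nontrivial on every meridian, then
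\[
\dim H^1(U,\C_\chi)\leq7.
\]

We apply this to Milnor fibres in \S\ref{ss:milnor}. Theorem~\ref{thm:milnor} shows that $\Delta_\A(t)/(t-1)^{n-1}$ divides one of
\[
\Phi_3^4,\qquad\Phi_2^2\,\Phi_4^7,\qquad\Phi_5^3.
\]
In particular $b_1(F)\leq n+15$, which settles the boundedness problem. The bound $e_2\leq2$ is sharp. We do not prove the expected sharp bounds for $e_3$ and $e_4$, and we do not exclude eigenvalues of order $5$.

Finally, in \S\ref{ss:cusps}, we answer Libgober's question: the exponent of $t^2-t+1$ is at most $14$ (Theorem~\ref{thm:cusps}).

\section{Preliminaries}\label{sec:prelim}

We fix notation in \S\ref{ss:arr} and \S\ref{ss:local}, where we also state the two substantial results that we quote for arrangements. In \S\ref{ss:covers}, we express twisted cohomology in terms of holomorphic forms. The section ends with a lemma from linear algebra in \S\ref{ss:average}.

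\subsection{Line arrangements}\label{ss:arr}
Let $U$ be the projective complement of $\A$. By Zariski's theorem on hyperplane sections, passing to a general plane section changes neither $\pi_1(U)$ nor its meridians. It therefore preserves first cohomology with local coefficients. So we assume from now on that $\A=\{H_1,\ldots,H_n\}$ is a set of lines in $\P^2$, not all through one point.

The letter $p$ ranges over the intersection points of $\A$, and $m_p\geq2$ is the number of lines through $p$. The points with $m_p\geq3$ are the cyclic flats of rank two. Counting pairs of lines gives
\begin{equation}\label{eq:pairs}
\sum_p m_p(m_p-1)=n^2-n.
\end{equation}

\begin{theorem}[Prop.\ 11.3.1, \cite{Lan03}]\label{thm:langer}
If $m_p\leq2n/3$ for all $p$, then
\[
\sum_pm_p\geq\frac{n^2}3+n.
\]
\end{theorem}
By \eqref{eq:pairs}, the conclusion is equivalent to
\begin{equation}\label{eq:langer2}
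\sum_pm_p(m_p-2)\leq\frac23n^2-2n.
\end{equation}

\subsection{Local systems and the Milnor fibre}\label{ss:local}
A character $\chi\colon\pi_1(U)\to\C^\times$ is determined by its values $t_1,\ldots,t_n$ on the meridians, which satisfy $t_1\cdots t_n=1$. Let $\C_\chi$ be the corresponding local system. We say that $\chi$ has \emph{full support} if $t_i\neq1$ for all $i$.

\begin{theorem}[\cite{BW15}]\label{thm:BW}
For each $k$, the set of characters $\chi$ with $\dim H^1(U,\C_\chi)\geq k$ is a finite union of torsion translates of subtori.
\end{theorem}

If $\lambda$ is a root of unity of order $N>1$, with $N\mid n$, then the exponent $e_N$ in \eqref{eq:Delta} equals $\dim H^1(U,\C_\chi)$ for $\chi=(\lambda,\ldots,\lambda)$; see \cite{CS95}. We set $e_N=0$ if $N\nmid n$.

\begin{example}\label{ex:hesse}
The Hesse arrangement has $12$ lines, $9$ quadruple points and $12$ double points, and $e_2=e_4=2$. The dual Hesse arrangement has $9$ lines and $12$ triple points, and $e_3=2$. See \cite{PS17}.
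\end{example}

\subsection{Cyclic covers}\label{ss:covers}
For the sake of \S\ref{ss:cusps}, we work here with any reduced curve $C\subseteq\P^2$ and its complement $U$. Let $\chi$ be a character of finite order which is nontrivial on the meridian of every component of $C$. We use the following notation.
\begin{itemize}
\item $\sigma\colon Y\to\P^2$ is a sequence of blow-ups over singular points of $C$ such that $\sigma^{-1}(C)$ has normal crossings.
\item $L\in H^2(Y,\Z)$ is the pullback of the class of a line.
\item $U'\to U$ is the cyclic cover defined by $\ker\chi$, and $G$ is its group.
\item $\pi\colon Z\to Y$ is the normalization of $Y$ in $U'$.
\end{itemize}
The surface $Z$ has only quotient singularities. So its cohomology satisfies Poincar\'e duality over $\C$ and carries a pure Hodge structure \cite{Ste77}. Since $Y=Z/G$, we have $H^*(Z,\C)^G=H^*(Y,\C)$.

An irreducible curve $\Gamma\subseteq Y$ has an \emph{exponent} $\beta\in[0,1)$, defined by requiring that $\chi$ take the value $\exp(2\pi\ii\beta)$ on its meridian. The cover is branched along $\Gamma$ if and only if $\beta\neq0$.

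Let $V_\chi\subseteq H^{1,0}(Z)$ be the eigenspace of $G$ whose elements, regarded as multivalued forms on $U$, have monodromy $\chi^{-1}$. The next lemma is well known (see \cite{Lib01}), and we recall the argument.

\begin{lemma}\label{lem:hodge}
We have $\dim H^1(U,\C_\chi)=\dim V_\chi+\dim V_{\bar\chi}$.
\end{lemma}
\begin{proof}
The left side is the dimension of either of the two conjugate eigenspaces of $H^1(U',\C)$ belonging to $\chi^{\pm1}$. Consider the $G$-equivariant exact sequence
\[
0\to H^1(Z,\C)\to H^1(U',\C)\to\bigoplus_{\Gamma'}\C\cdot[\Gamma']\to H^2(Z,\C),
\]
where $\Gamma'$ runs over the components of $Z\setminus U'$. If $\Gamma'$ dominates a component of $C$, then it is fixed by an element of $G$ on which $\chi$ is nontrivial. Such curves do not contribute to the $\chi^{\pm1}$-eigenspaces of the third term. The other curves $\Gamma'$ are contracted by $\sigma\pi$, so their intersection matrix is negative definite and their classes are linearly independent.

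Hence $H^1(Z,\C)$ and $H^1(U',\C)$ have the same $\chi^{\pm1}$-eigenspaces. Now apply the Hodge decomposition.
\end{proof}

\subsection{Hermitian forms and averaging}\label{ss:average}

\begin{lemma}\label{lem:average}
Let $h$ be a positive definite Hermitian form on a complex vector space $V$ of dimension $b\geq1$. Let $w_1,\ldots,w_k$ be positive semidefinite Hermitian forms on $V$, with $w_j$ of rank at most $\rho_j$. Suppose that
\[
\sum_ja_jw_j=c\,h\qquad\text{and}\qquad\sum_jw_j(u,u)^2=h(u,u)^2\quad\text{for all }u\in V,
\]
for some real numbers $a_j$ and $c$. Then
\[
\sum_ja_j^2\,\frac{\rho_j}{\rho_j+1}\;\geq\;c^2\,\frac b{b+1}.
\]
\end{lemma}
\begin{proof}
We may discard the indices with $\rho_j=0$. Use $h$ to regard each $w_j$ as an operator, and put $\tau_j=\tr w_j$.

In orthonormal coordinates, the mean of $|u_r|^2|u_s|^2$ over the unit sphere is $(1+\delta_{rs})/(b(b+1))$. Diagonalizing $w_j$, we see that the mean of $w_j(u,u)^2$ is $(\tau_j^2+\tr w_j^2)/(b(b+1))$. Also $\tr w_j^2\geq\tau_j^2/\rho_j$, because $w_j$ has at most $\rho_j$ nonzero eigenvalues. Averaging the second hypothesis therefore gives
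\[
b(b+1)=\sum_j(\tau_j^2+\tr w_j^2)\geq\sum_j\frac{\rho_j+1}{\rho_j}\,\tau_j^2.
\]
The trace of the first hypothesis is $cb=\sum_ja_j\tau_j$. By the Cauchy--Schwarz inequality,
\[
c^2b^2\leq b(b+1)\sum_ja_j^2\,\frac{\rho_j}{\rho_j+1}.\qedhere
\]
\end{proof}

\section{The ideal of local pairs}\label{sec:pairs}

We now multiply eigenforms by their conjugates and decompose the result along the exceptional curves of $Y$. All of our bounds come from the relations among the pieces.

\subsection{Relations among the local products}\label{ss:relations}
We keep the notation of \S\ref{ss:covers}. For $u,v\in V_\chi$, the class $\ii u\cup\bar v$ is $G$-invariant. So there is a unique $\Theta(u,v)\in H^2(Y,\C)$ with
\[
\pi^*\Theta(u,v)=\ii u\cup\bar v.
\]
For a curve $\Gamma\subseteq Y$, we write $\Theta\cdot\Gamma$ for the Hermitian form $(u,v)\mapsto\Theta(u,v)\cdot\Gamma$, and we put $h\coloneqq\Theta\cdot L$.

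\begin{proposition}\label{prop:theta}
Let $\Gamma\subseteq Y$ be an irreducible curve.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item\label{th.pos} The form $\Theta\cdot\Gamma$ is positive semidefinite, and $h$ is positive definite.
\item\label{th.branch} If $\pi$ is branched along $\Gamma$, then $\Theta\cdot\Gamma=0$.
\item\label{th.rank} Suppose $\Gamma\cong\P^1$ is not in the branch locus and meets it transversally in $m\geq1$ smooth points, on curves with exponents $\beta_1,\ldots,\beta_m$. Then $\Theta\cdot\Gamma$ has rank at most $\beta_1+\cdots+\beta_m-1$.
\item\label{th.square} $\Theta(u,u)^2=0$ for all $u\in V_\chi$.
\end{enumerate}
\end{proposition}
\begin{proof}
\ref{th.pos} Let $\Gamma'$ be the normalization of a component of $\pi^{-1}(\Gamma)$. By the projection formula,
\begin{equation}\label{eq:integral}
\deg(\Gamma'/\Gamma)\;\Theta(u,v)\cdot\Gamma=\int_{\Gamma'}\ii u\wedge\bar v.
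\end{equation}
So $\Theta\cdot\Gamma$ is positive semidefinite, and its kernel consists of the forms whose pullback to $\Gamma'$ is zero. A nonzero holomorphic form has nonzero pullback to the preimage of a general line. Hence $h$ is positive definite.

\ref{th.branch} The inertia group of $\Gamma$ acts trivially on $\Gamma'$ and by a nontrivial character on $V_\chi$. So every $u\in V_\chi$ pulls back to zero on $\Gamma'$.

\ref{th.rank} Choose an affine coordinate $s$ on $\Gamma$ in which the branch points $s_1,\ldots,s_m$ are finite. The pullback of $u\in V_\chi$ to $\Gamma'$ has the form
\[
g(s)\prod_{j=1}^m(s-s_j)^{-\beta_j}\,ds
\]
for a rational function $g$. It is holomorphic on $\Gamma'$ only if $g$ is a polynomial of degree at most $\sum_j\beta_j-2$. By \eqref{eq:integral}, the form $\Theta\cdot\Gamma$ factors through this space of polynomials.

\ref{th.square} We have $u\cup u=0$, and $\pi^*$ is injective.
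\end{proof}

The form $h$ identifies the conjugate space $\overline{V_\chi}$ with the dual of $V_\chi$. In the setting of isotrivial fibrations, a pairing of this kind appears as a Mordell--Weil height; compare \cite{Klo17}.

We return to the arrangement $\A$. Let $\chi$ have finite order and full support, and write $t_i=\exp(2\pi\ii\alpha_i)$ with $0<\alpha_i<1$. Take $Y$ to be the blow-up at the points with $m_p\geq3$, with exceptional curves $E_p$. For every intersection point $p$, put
\[
\alpha_p\coloneqq\sum_{H_i\ni p}\alpha_i,\qquad
\rho_p\coloneqq\begin{cases}\alpha_p-1&\text{if }\alpha_p\in\Z,\\0&\text{otherwise.}\end{cases}
\]
Replacing $\chi$ by $\bar\chi$ replaces each $\alpha_i$ by $1-\alpha_i$. So the corresponding numbers $\bar\rho_p$ satisfy
\begin{equation}\label{eq:rho}
\rho_p+\bar\rho_p\leq m_p-2.
\end{equation}

\begin{definition}
The \emph{local product} at $p$ is $w_p\coloneqq\Theta\cdot E_p$ if $m_p\geq3$, and $w_p\coloneqq0$ if $m_p=2$. We regard it as an element of bidegree $(1,1)$ in the ring $\C[V_\chi]\otimes\C[\overline{V_\chi}]$. The \emph{ideal of local pairs} $\fra_\chi$ is generated by the $w_p$.
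\end{definition}

At a triple point, for instance, $w_p$ is the product of a linear form on $V_\chi$ with its conjugate, like a generator of the ideal of pairs in \cite{DS21}.

\begin{theorem}\label{thm:relations}
Each generator $w_p$ of $\fra_\chi$ is positive semidefinite of rank at most $\rho_p$. Moreover,
\begin{align}
\sum_{p\in H_i}w_p&=h&&\text{for each line }H_i,\label{eq:linear}\\
\sum_pw_p(u,u)^2&=h(u,u)^2&&\text{for each }u\in V_\chi.\label{eq:quadratic}
\end{align}
\end{theorem}
\begin{proof}
The exponent of $E_p$ is the fractional part of $\alpha_p$. So the first claim follows from Proposition~\ref{prop:theta}\ref{th.pos}--\ref{th.rank}.

The classes $L$ and $E_p$ form an orthogonal basis of $H^2(Y,\C)$, with $L^2=1$ and $E_p^2=-1$. Hence
\[
\Theta=hL-\sum_pw_pE_p.
\]
The strict transform of $H_i$ has class $L-\sum_{p\in H_i}E_p$, where the sum is over the points that were blown up. It lies in the branch locus, because $\chi$ has full support. Now \eqref{eq:linear} is Proposition~\ref{prop:theta}\ref{th.branch}, and \eqref{eq:quadratic} is Proposition~\ref{prop:theta}\ref{th.square}.
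\end{proof}

\subsection{The dimension inequality}\label{ss:inequality}

\begin{theorem}\label{thm:ineq}
Let $\chi$ have finite order and full support, and let $b=\dim V_\chi$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item\label{ineq.b} We have
\[
n+\sum_p\Big(\frac{m_p^2}{\rho_p+1}-m_p\Big)\leq\frac{n^2}{b+1}.
\]
\item\label{ineq.one} If $b\geq1$, then $\sum_{p\,:\,\rho_p\geq1}m_p^2\geq n^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
\ref{ineq.b} Summing \eqref{eq:linear} over all lines gives $\sum_pm_pw_p=nh$. So Lemma~\ref{lem:average} shows that
\[
\sum_pm_p^2\Big(1-\frac1{\rho_p+1}\Big)\geq n^2\Big(1-\frac1{b+1}\Big).
\]
This also holds, trivially, when $b=0$. Now substitute $\sum_pm_p^2=n^2-n+\sum_pm_p$, which follows from \eqref{eq:pairs}.

\ref{ineq.one} Apply Lemma~\ref{lem:average} to a one-dimensional subspace of $V_\chi$. There, $w_p$ has rank at most $\min(\rho_p,1)$.
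\end{proof}

\begin{example}[Example~\ref{ex:hesse} continued]
Take all $\alpha_i$ equal to $\alpha$. For the Hesse arrangement, the left side of Theorem~\ref{thm:ineq}\ref{ineq.b} is $72=12^2/2$ when $\alpha=1/2$, and it is $48=12^2/3$ when $\alpha=3/4$. For the dual Hesse arrangement with $\alpha=2/3$, it is $27=9^2/3$. The dimensions of $V_\chi$ are $1$, $2$ and $2$, so equality holds in all three cases.
\end{example}

\begin{example}
The icosidodecahedral arrangement has $16$ lines, $15$ quadruple points and $30$ double points. For $\alpha=1/2$, the left side is $136>16^2/2$. So $e_2=0$, as Yoshinaga \cite{Yos20} found.
\end{example}

\subsection{The uniform bound}\label{ss:uniform}
In order to use Theorem~\ref{thm:langer}, we must first rule out points of very large multiplicity.

\begin{lemma}\label{lem:bigpoint}
If $V_\chi\neq0$ for some $\chi$ of finite order and full support, then $m_p\leq2n/3$ for all $p$.
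\end{lemma}
\begin{proof}
Suppose that a point $q$ lies on $m$ lines and misses $k=n-m$ lines, with $m>2k$. Since $\A$ is not a pencil, $k\geq1$. Fix $u\in V_\chi$ with $h(u,u)=1$, and write $w_p$ for the number $w_p(u,u)\geq0$. Put $g=1-w_q$, which is nonnegative by \eqref{eq:linear}.

In the sums below, $p$ ranges over the points other than $q$ with $m_p\geq3$. At most one line through $p$ contains $q$, so the number $k_p$ of lines through $p$ that miss $q$ is at least $2$. Summing \eqref{eq:linear} over the lines through $q$, and then over the remaining lines, gives
\[
mg\leq\sum_pw_p\qquad\text{and}\qquad k=\sum_pk_pw_p\geq2\sum_pw_p.
\]
Hence $g\leq k/(2m)<1/4$. By \eqref{eq:quadratic},
\[
\sum_pw_p^2=1-w_q^2=g(2-g)<\tfrac12.
\]
Counting pairs among the $k$ lines gives $\sum_pk_p^2\leq2\sum_pk_p(k_p-1)\leq2k(k-1)$. The Cauchy--Schwarz inequality now yields
\[
k^2\leq\Big(\sum_pk_p^2\Big)\Big(\sum_pw_p^2\Big)\leq k(k-1),
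\]
which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\A$ be a central complex arrangement of rank at least $3$, with projective complement $U$. For every character $\chi$ with full support,
\[
\dim H^1(U,\C_\chi)\leq7.
\]
\end{theorem}
\begin{proof}
Full support is a Zariski open condition, and torsion points are dense in a torsion translate of a subtorus. So by Theorem~\ref{thm:BW} we may assume that $\chi$ has finite order.

Let $b=\dim V_\chi$ and $\bar b=\dim V_{\bar\chi}$. By Lemma~\ref{lem:hodge}, we must show that $b+\bar b\leq7$. We may assume that $b\geq\bar b$ and $b\geq1$. Then $\sum_pm_p>n^2/3$, by Lemma~\ref{lem:bigpoint} and Theorem~\ref{thm:langer}.

By \eqref{eq:rho}, we have $\rho_p+1\leq m_p-1$. So Theorem~\ref{thm:ineq}\ref{ineq.b}, the Cauchy--Schwarz inequality and \eqref{eq:pairs} give
\[
\frac{n^2}{b+1}>\sum_p\frac{m_p}{m_p-1}\geq\frac{\big(\sum_pm_p\big)^2}{\sum_pm_p(m_p-1)}>\frac{n^2}9.
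\]
Thus $b\leq7$, which finishes the proof when $\bar b=0$.

In general, \eqref{eq:rho} also gives
\[
\frac1{\rho_p+1}+\frac1{\bar\rho_p+1}\geq\frac4{\rho_p+\bar\rho_p+2}\geq\frac4{m_p}.
\]
Adding the inequalities of Theorem~\ref{thm:ineq}\ref{ineq.b} for $\chi$ and $\bar\chi$, we find
\[
\frac1{b+1}+\frac1{\bar b+1}>\frac2{n^2}\sum_pm_p>\frac23.
\]
If $\bar b\geq1$, this forces $\bar b=1$ and $b\leq4$.
\end{proof}

\begin{remark}
Some hypothesis on the rank and the support is needed. For $n$ lines through a point, a nontrivial character has $\dim H^1=n-2$. Pulling back to a larger arrangement gives characters without full support whose first cohomology is arbitrarily large.
\end{remark}

\subsection{Applications to Milnor fibres}\label{ss:milnor}

\begin{theorem}\label{thm:milnor}
Let $\A$ be a central complex arrangement of rank at least $3$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
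\item\label{mil.order} $e_N=0$ for all $N\geq6$.
\item\label{mil.coprime} If $N,N'>1$ are coprime, then $e_N=0$ or $e_{N'}=0$.
\item\label{mil.mult} $e_2\in\{0,2\}$, $e_3\leq4$, $e_4\leq7$ and $e_5\leq3$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\alpha\in(0,1)$ be a fraction with reduced denominator $N\mid n$. Let $b(\alpha)=\dim V_\chi$ for the character with all $\alpha_i$ equal to $\alpha$. Then
\[
e_N=b(\alpha)+b(1-\alpha)
\]
by Lemma~\ref{lem:hodge}. Here $\rho_p=\alpha m_p-1$ if $N\mid m_p$, and $\rho_p=0$ otherwise.

We may assume that some $e_N$ is positive, so that Theorem~\ref{thm:langer} and \eqref{eq:langer2} apply by Lemma~\ref{lem:bigpoint}. If $e_N>0$, then Theorem~\ref{thm:ineq}\ref{ineq.one} gives
\begin{equation}\label{eq:resonant}
\sum_{p\,:\,N\mid m_p,\ m_p\geq3}m_p^2\geq n^2.
\end{equation}

\ref{mil.order} For $m\geq6$ we have $m^2\leq\frac32m(m-2)$. So if $N\geq6$, the left side of \eqref{eq:resonant} is at most $n^2-3n$, by \eqref{eq:langer2}. Hence $e_N=0$.

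\ref{mil.coprime} Suppose that both exponents are positive. Let $c_p$ count how many of the two sums \eqref{eq:resonant}, for $N$ and for $N'$, contain $p$. If $c_p=1$ then $m_p\geq3$, and if $c_p=2$ then $m_p\geq6$. So $c_pm_p\leq3(m_p-2)$ for all $p$. By \eqref{eq:langer2},
\[
2n^2\leq\sum_pc_pm_p^2\leq3\sum_pm_p(m_p-2)\leq2n^2-6n,
\]
which is a contradiction.

\ref{mil.mult} Fix $N$ with $e_N>0$, and put
\[
x=\frac1{n^2}\sum_{N\mid m_p}m_p,\qquad y=\frac1{n^2}\sum_{N\nmid m_p}m_p(m_p-1).
\]
We have
\[
x+y>\tfrac13,\qquad(N-1)x+y<1,\qquad y<x.
\]
The first inequality follows from Theorem~\ref{thm:langer}, and the second from \eqref{eq:pairs}. The third follows from \eqref{eq:resonant}, because $\sum_{N\mid m_p}m_p^2=n^2-n+n^2(x-y)$. In this notation, Theorem~\ref{thm:ineq}\ref{ineq.b} implies
\begin{equation}\label{eq:xy}
\frac1{b(\alpha)+1}>\Big(\frac1\alpha-1\Big)x+y.
\end{equation}
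We bound the right side from below in each case:
\[
\begin{array}{c|l|l}
\alpha&\text{right side of \eqref{eq:xy}}&\text{conclusion}\\\hline
1/2&x+y>\frac13&b(\alpha)\leq1\\[2pt]
1/3&2x+y\geq\frac32(x+y)>\frac12&b(\alpha)=0\\[2pt]
2/3&\frac12x+y\geq\frac12(x+y)>\frac16&b(\alpha)\leq4\\[2pt]
2/5&\frac32x+y\geq x+y>\frac13&b(\alpha)\leq1\\[2pt]
3/5&\frac23x+y=\frac{10}9(x+y)-\frac19(4x+y)>\frac7{27}&b(\alpha)\leq2
\end{array}
\]
Thus $e_2=2b(1/2)\in\{0,2\}$, $e_3\leq4$ and $e_5\leq3$. The bound on $e_4$ is a case of Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:betti}
For every central complex arrangement of $n$ hyperplanes of rank at least $3$,
\[
n-1\leq b_1(F)\leq n+15.
\]
Only finitely many polynomials occur as $\Delta_\A(t)/(t-1)^{n-1}$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:milnor}, this polynomial divides $\Phi_3^4$, $\Phi_2^2\Phi_4^7$ or $\Phi_5^3$. These have degrees $8$, $16$ and $12$.
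\end{proof}

\begin{remark}
Suppose that $3$ is the only multiplicity divisible by $3$. For $N=3$, we then have $2x+y=1-1/n$. Theorem~\ref{thm:ineq}\ref{ineq.b} gives
\[
\frac1{b(2/3)+1}\geq\frac x2+y+\frac1n>\frac14,
\]
so $e_3\leq2$. This recovers the bound from \cite{PS17}.
\end{remark}

\begin{remark}\label{rem:five}
Our inequalities alone cannot exclude order $5$. The numerical data of a net with five classes of $d\geq6$ lines, having only double points within each class, satisfy all of them. The nonexistence of such nets needs the separate argument of Stipins and Yuzvinsky; see \cite{Yuz09}.
\end{remark}

\subsection{The case of curves with nodes and cusps}\label{ss:cusps}
Let $C$ be an irreducible plane curve of degree $d$ whose only singularities are nodes and $\kappa$ ordinary cusps. Its Alexander polynomial is $(t^2-t+1)^b$, and $b=0$ unless $6\mid d$. If $6\mid d$, then $b=\dim H^1(U,\C_\chi)$ for either character $\chi$ of order $6$; see \cite{Lib82,Lib01}.

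For even $d\geq6$, Miyaoka's inequality \cite{Miy84} for the double plane gives the Hirzebruch--Ivinskis bound \cite{Hir86}
\begin{equation}\label{eq:HI}
\kappa\leq\frac5{16}d^2-\frac38d.
\end{equation}

\begin{theorem}\label{thm:cusps}
With this notation,
\[
\kappa\geq\frac b{b+1}\cdot\frac{d^2}3.
\]
Consequently $b\leq14$.
\end{theorem}
\begin{proof}
We may assume that $b\geq1$, so that $6\mid d$. Let $Y$ be obtained by three blow-ups over each cusp $p$, with total exceptional classes $\epsilon_{p,1},\epsilon_{p,2},\epsilon_{p,3}$. The exceptional curves over $p$ have classes
\[
\epsilon_{p,1}-\epsilon_{p,2}-\epsilon_{p,3},\qquad\epsilon_{p,2}-\epsilon_{p,3},\qquad\epsilon_{p,3},
\]
and they appear in $\sigma^*C$ with multiplicities $2$, $3$ and $6$. Put $D_p=2\epsilon_{p,1}+\epsilon_{p,2}+\epsilon_{p,3}$. Then $D_p^2=-6$, and the strict transform of $C$ has class $dL-\sum_pD_p$.

Let $\chi$ have order $6$, and put $w_p=\Theta\cdot\epsilon_{p,3}$. The first two exceptional curves over $p$ are branched, so Proposition~\ref{prop:theta}\ref{th.branch} gives
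\[
\Theta=hL-\sum_pw_pD_p.
\]
The strict transform of $C$ is branched as well. By Proposition~\ref{prop:theta}\ref{th.branch} and \ref{th.square},
\begin{equation}\label{eq:cusprel}
6\sum_pw_p=dh,\qquad6\sum_pw_p(u,u)^2=h(u,u)^2.
\end{equation}

The third exceptional curve is not branched, and it meets three branch curves. If $C$ has exponent $1/6$, their exponents are $\frac16,\frac13,\frac12$. Then every $w_p$ vanishes by Proposition~\ref{prop:theta}\ref{th.rank}, so $h=0$ and $V_\chi=0$.

If $C$ has exponent $5/6$, their exponents are $\frac56,\frac23,\frac12$. Then each $w_p$ has rank at most $1$, and $\dim V_\chi=b$ by Lemma~\ref{lem:hodge}. By \eqref{eq:cusprel}, we may apply Lemma~\ref{lem:average} to the forms $\sqrt6\,w_p$, with $a_p=\sqrt6$ and $c=d$. This gives $3\kappa\geq d^2\,b/(b+1)$.

Together with \eqref{eq:HI}, we obtain $b/(b+1)<15/16$. Hence $b\leq14$.
\end{proof}

\begin{example}
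For sextics with $b=1,2,3$, Theorem~\ref{thm:cusps} requires at least $6$, $8$ and $9$ cusps. These values are attained by the classical examples. For $d=12$ and $b=4$, it requires at least $39$ cusps, which is the number on the curve constructed in \cite{CL14}.
\end{example}

The inequalities of Theorems~\ref{thm:ineq} and \ref{thm:cusps} are sharp in these examples, while the uniform constants are larger than any known value. We end with the questions that remain.

\begin{question}\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item What are the optimal constants in Theorems~\ref{thm:main} and \ref{thm:cusps}?
\item Are $e_3$ and $e_4$ always at most $2$?
\item Can the argument that excludes nets with five classes be extended to show that $e_5=0$?
\end{enumerate}
\end{question}

\begin{thebibliography}{CDO03}

\bibitem[BW15]{BW15} N.~Budur and B.~Wang, \emph{Cohomology jump loci of quasi-projective varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{48} (2015).

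\bibitem[CL14]{CL14} J.~I. Cogolludo-Agust\'in and A.~Libgober, \emph{Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. \textbf{697} (2014).

\bibitem[CDO03]{CDO03} D.~C. Cohen, A.~Dimca and P.~Orlik, \emph{Nonresonance conditions for arrangements}, Ann. Inst. Fourier \textbf{53} (2003).

\bibitem[CS95]{CS95} D.~C. Cohen and A.~I. Suciu, \emph{On Milnor fibrations of arrangements}, J. London Math. Soc. (2) \textbf{51} (1995).

\bibitem[DGS75]{DGS75} P.~Delsarte, J.~M. Goethals and J.~J. Seidel, \emph{Bounds for systems of lines, and Jacobi polynomials}, Philips Res. Rep. \textbf{30} (1975).

\bibitem[DS21]{DS21} G.~Denham and A.~Steiner, \emph{Geometry of logarithmic derivations of hyperplane arrangements}, arXiv preprint, 2021.

\bibitem[Dim17]{Dim17} A.~Dimca, \emph{Hyperplane arrangements: an introduction}, Universitext, Springer, 2017.

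\bibitem[FY07]{FY07} M.~Falk and S.~Yuzvinsky, \emph{Multinets, resonance varieties, and pencils of plane curves}, Compos. Math. \textbf{143} (2007).

\bibitem[Hir86]{Hir86} F.~Hirzebruch, \emph{Singularities of algebraic surfaces and characteristic numbers}, Contemp. Math. \textbf{58}, Part I (1986).

\bibitem[Klo13]{Klo13} R.~Kloosterman, \emph{Cuspidal plane curves, syzygies and a bound on the MW-rank}, J. Algebra \textbf{375} (2013).

\bibitem[Klo17]{Klo17} R.~Kloosterman, \emph{Mordell--Weil lattices and toric decompositions of plane curves}, Math. Ann. \textbf{367} (2017).

\bibitem[Lan03]{Lan03} A.~Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. (3) \textbf{86} (2003).

\bibitem[Lib82]{Lib82} A.~Libgober, \emph{Alexander polynomial of plane algebraic curves and cyclic multiple planes}, Duke Math. J. \textbf{49} (1982).

\bibitem[Lib01]{Lib01} A.~Libgober, \emph{Characteristic varieties of algebraic curves}, in: Applications of algebraic geometry to coding theory, physics and computation, Kluwer, 2001.

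\bibitem[Lib07]{Lib07} A.~Libgober, \emph{Problems in topology of the complements to plane singular curves}, in: Singularities in geometry and topology, World Scientific, 2007.

\bibitem[LY00]{LY00} A.~Libgober and S.~Yuzvinsky, \emph{Cohomology of the Orlik--Solomon algebras and local systems}, Compositio Math. \textbf{121} (2000).

\bibitem[Mas96]{Mas96} D.~B. Massey, \emph{Perversity, duality and arrangements in $\C^3$}, Topology Appl. \textbf{73} (1996).

\bibitem[Miy84]{Miy84} Y.~Miyaoka, \emph{The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. \textbf{268} (1984).

\bibitem[PS17]{PS17} S.~Papadima and A.~I. Suciu, \emph{The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy}, Proc. London Math. Soc. (3) \textbf{114} (2017).

\bibitem[Ste77]{Ste77} J.~H.~M. Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in: Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

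\bibitem[Wel74]{Wel74} L.~R. Welch, \emph{Lower bounds on the maximum cross correlation of signals}, IEEE Trans. Inform. Theory \textbf{20} (1974).

\bibitem[Xie26]{Xie26} B.~Xie, \emph{Combinatorial nonresonance theorems for hyperplane arrangement complements}, arXiv:2605.01408.

\bibitem[Yos20]{Yos20} M.~Yoshinaga, \emph{Double coverings of arrangement complements and $2$-torsion in Milnor fiber homology}, Eur. J. Math. \textbf{6} (2020).

\bibitem[Yuz09]{Yuz09} S.~Yuzvinsky, \emph{A new bound on the number of special fibers in a pencil of curves}, Proc. Amer. Math. Soc. \textbf{137} (2009).

\end{thebibliography}

\end{document}
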